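\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\NE}{\overline{\rm NE}}
\newcommand{\IH}{I\!H}
\newcommand{\IC}{I\!C}

\title[Finiteness of extremal rays]{A problem of Kawamata, Matsuda and Matsuki and finiteness of extremal rays on smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

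\begin{document}

\begin{abstract}
We prove that a smooth projective variety of non-negative Kodaira dimension has only finitely many extremal rays, in any dimension and any characteristic. This settles the smooth case of a problem of Kawamata, Matsuda and Matsuki, whose answer is known to be negative for terminal threefolds. Over the complex numbers, we prove the same for all non-uniruled projective manifolds, with bounds depending only on the dimension and the degree.
\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

We work over an algebraically closed field $k$. Varieties are irreducible and reduced. Let $X$ be a smooth projective variety of dimension $n$. By an \emph{extremal ray} of $X$, we always mean an extremal ray $R$ of the closed cone of curves $\NE(X)$ such that $K_X \cdot R < 0$. Its \emph{locus} $E(R)$ is the Zariski closure of the union of the curves whose classes are in $R$. Mori's cone theorem (\cite{Mo82}, \cite[Theorem III.1.2]{Ko96}) says that
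$$\NE(X) = \NE(X)_{K_X \ge 0} + \sum_{R} R\,\, ,$$
where $R$ runs over the extremal rays, and that each $R$ is spanned by a rational curve $C$ with $0 < -K_X \cdot C \le n+1$.

The extremal rays are the possible first steps of the minimal model program for $X$. They may accumulate toward the hyperplane $K_X = 0$, as they do for the blow-up of $\BP^2_{\C}$ at nine very general points. This surface is of course uniruled. In 1987, Kawamata, Matsuda and Matsuki asked the following (\cite[Problem 4-2-5]{KMM87}, see also \cite[Remark III.1.2.5.1]{Ko96} and \cite[Section 1]{Le18}):

\begin{question}\label{ques11}
Is the number of extremal rays finite if $\kappa(X) \ge 0$?
\end{question}

The question was posed for log terminal pairs, and in that generality Uehara \cite{Ue04} gave a negative answer. Lesieutre \cite{Le18} then found a counterexample without boundary, namely a threefold with terminal singularities. On the positive side, the cone theorem gives finiteness when $K_X$ is big. Mori's classification gives it for smooth complex varieties of dimension at most three (see \cite{Mo82}, \cite{Fu02}). To our knowledge, the case of smooth varieties of arbitrary dimension has remained open.

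We show that the answer in this case is affirmative:

\begin{theorem}\label{thm12}
A smooth projective variety $X$ has only finitely many extremal rays in each of the following cases:
\begin{enumerate}
\item $\kappa(X) \ge 0$, and $k$ is of arbitrary characteristic;
\item $X$ is not uniruled, and $k = \C$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm12} comes from a statement with no assumption on $K_X$. By an \emph{alteration} of a projective variety $Z$, we mean a surjective generically finite morphism $W \to Z$ from a smooth projective variety $W$. Alterations exist by \cite[Theorem 4.1]{dJ96}. For $d = \dim W$, we set
$$\lambda(W) := \sum_{0 \le 2j < d} (d-2j)\, b_{2j}(W)\,\, ,$$
where $b_i(W)$ is the $i$-th Betti number. The main theorem of this paper is:

\begin{theorem}\label{thm13}
Let $X$ be a smooth projective variety. Let $Z_1, \ldots, Z_m$ be closed subvarieties of $X$ different from $X$, and let $W_i \to Z_i$ be alterations. Then at most
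$$\lambda(W_1) + \cdots + \lambda(W_m)$$
extremal rays of $X$ have their loci in $Z_1 \cup \cdots \cup Z_m$. In particular, the union of the loci of infinitely many extremal rays is always Zariski dense in $X$.
\end{theorem}

If $\kappa(X) \ge 0$, then all the loci lie in one pluricanonical divisor. So Theorem \ref{thm12} (1) follows at once. For (2), recall that $K_X$ is pseudo-effective when $X$ is a non-uniruled complex projective manifold (\cite[Corollary 0.3]{BDPP13}). Thus (2) is the case $D = K_X$ of the next theorem.

\begin{theorem}\label{thm14}
Let $X$ be a smooth complex projective variety and let $D$ be a pseudo-effective Cartier divisor on $X$. Then $D \cdot R < 0$ for only finitely many extremal rays $R$.
\end{theorem}

It is natural to ask how the finitely many rays behave when $X$ varies. Our method gives the following uniform version of Theorem \ref{thm12} (2).

\begin{theorem}\label{thm15}
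For positive integers $n$ and $\delta$, there is an integer $N = N(n, \delta)$ with the following property. If $X \subset \BP^r_{\C}$ is a non-uniruled smooth projective variety of dimension $n$ and degree $\delta$, then $X$ has at most $N$ extremal rays, and each of them is spanned by a rational curve of degree at most $N$.
\end{theorem}

As an application, a fixed iterate of any surjective endomorphism of a non-uniruled complex projective manifold descends to all of its extremal contractions (Corollary \ref{cor54}).

The closest earlier work is that of Wi\'sniewski \cite{Wi98}, to whom we owe the idea of counting extremal rays by means of the hard Lefschetz theorem. He considered the rays $R$ such that the hard Lefschetz property of $H^*(X)$ fails along the whole hyperplane $R^{\perp}$. He showed that they are finite in number and that the other rays have a very restricted geometry. These other rays are the difficulty in Question \ref{ques11}. They include the rays of $(-1)$-curves, of blow-ups of codimension two centers and of flips of smooth fourfolds, and there can be infinitely many of them. We also note that Meng and Zhang \cite[Section 6]{MZ18} used the top self-intersection form of a subvariety to control the rays whose contractions lower the dimension of that subvariety.

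We apply the hard Lefschetz theorem to the intersection cohomology of a subvariety $Z \not= X$ containing the loci, rather than to $X$. The pairs of points joined by a minimal rational curve of an extremal ray form a set of dimension at least $n$. This is one short of what is needed to violate the hard Lefschetz property on $X$, but it is enough on $Z$, however singular $Z$ may be. The argument is carried out directly on families of rational curves. It does not use the contraction theorem, and this is why it works in positive characteristic.

In Section \ref{sect2}, we put the hard Lefschetz theorem in the form we need. In Section \ref{sect3}, we deduce a finiteness criterion for families of rational curves (Theorem \ref{thm33}). Theorem \ref{thm13} is proved in Section \ref{sect4}, and Theorems \ref{thm14} and \ref{thm15} are proved in Section \ref{sect5}.

\section{Degeneracy of Lefschetz operators on subvarieties}\label{sect2}

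The goal of this section is Proposition \ref{prop23}.

We fix a prime number $\ell$ invertible in $k$ and put $\Lambda := \overline{\Q}_{\ell}$. We write $H^*(V)$ for the \'etale cohomology of $V$ with coefficients in $\Lambda$, and we trivialize the Tate twists. When $k = \C$, this is the singular cohomology with coefficients in $\Lambda$. For a smooth projective variety $V$, we denote the trace map on $H^{2\dim V}(V)$ by $\int_V$.

\begin{definition}\label{def21}
Let $g : W \to X$ be a morphism of smooth projective varieties which is generically finite onto its image, and put $d := \dim W$. Let $\eta \in H^2(X)$ be the class of an ample divisor. For an integer $e$ with $d < 2e \le 2d$, we define
$$\Omega_e(g, \eta) := \{\alpha \in H^2(X)\, |\, g^*\eta^e \notin (g^*\alpha)^{2e-d} \cdot H^{2d-2e}(W)\}\,\, .$$
\end{definition}

The class $g^*\eta$ need not be ample, and multiplication by its powers need not satisfy the hard Lefschetz theorem on $H^*(W)$. We therefore use the intersection cohomology of $g(W)$.

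For a projective variety $Z$ of dimension $d$, let $\IC_Z$ be its intersection complex, normalized to be perverse, and let $\IH^i(Z) := H^{i-d}(Z, \IC_Z)$. Then $\IH^*(Z)$ is a finite dimensional graded $H^*(Z)$-module, and $\IH^0(Z) = \Lambda$. We need the following results of Beilinson, Bernstein, Deligne and Gabber (\cite[Th\'eor\`emes 5.3.8, 5.4.5 and 5.4.10]{BBD82}):

\begin{theorem}\label{thm22}
Let $Z$ be a projective variety of dimension $d$ over $\overline{\F}_p$, where $p \not= \ell$.
\begin{enumerate}
\item If $\pi : W \to Z$ is a morphism from a smooth projective variety, then $R\pi_*\Lambda$ is a direct sum of shifts of simple perverse sheaves.
\item If $\eta \in H^2(Z)$ is the class of an ample line bundle, then the map $\eta^i : \IH^{d-i}(Z) \to \IH^{d+i}(Z)$ is bijective for all $i \ge 0$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop23}
The set $\Omega_e(g, \eta)$ lies in the zero set of a non-zero homogeneous polynomial on $H^2(X)$ of degree at most $(2e-d)\, b_{2d-2e}(W)$. In particular, it contains at most $(2e-d)\, b_{2d-2e}(W)$ linear hyperplanes.
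\end{proposition}

\begin{proof}
We first reduce to the case $k = \overline{\F}_p$. Spread out $X$, $W$, $g$ and the ample divisor over a finitely generated subring of $k$ in which $\ell$ is invertible. After localizing this ring, we obtain smooth projective families with geometrically connected fibers and a relatively ample divisor. Take the geometric fibers over a closed point. By the smooth and proper base change theorems, this does not change the cohomology rings, the map $g^*$ or the class $\eta$. The morphism $g$ remains generically finite onto its image, as this condition is equivalent to $\int_W g^*\eta^d \not= 0$. So we may assume that $k = \overline{\F}_p$.

Let $Z := g(W)$ and let $\pi : W \to Z$ be the induced morphism. Decompose $R\pi_*\Lambda[d]$ as in Theorem \ref{thm22} (1). Over a sufficiently small smooth dense open subset of $Z$, the complex $R\pi_*\Lambda$ is the local system $\pi_*\Lambda$, and our decomposition writes it as a sum of irreducible local systems. As $\pi_*\Lambda$ contains the constant sheaf, one of them is constant. The corresponding summand of $R\pi_*\Lambda[d]$ is $\IC_Z$.

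Taking cohomology, we find that $\IH^*(Z)$ is a direct summand of $H^*(W)$ as a graded $H^*(Z)$-module, hence also as a graded $H^*(X)$-module. Both are one dimensional in degree $0$. Therefore $1 \in \IH^0(Z)$, and so
$$g^*\eta^e = \eta^e \cdot 1 \in \IH^{2e}(Z) \subset H^{2e}(W)\,\, .$$

By Theorem \ref{thm22} (2), the spaces $\IH^{2d-2e}(Z)$ and $\IH^{2e}(Z)$ have the same dimension, which is at most $b_{2d-2e}(W)$. Choose bases of them and set
$$P(\alpha) := \det \big(\alpha^{2e-d} : \IH^{2d-2e}(Z) \to \IH^{2e}(Z)\big)$$
for $\alpha \in H^2(X)$. Then $P$ is a homogeneous polynomial of degree at most $(2e-d)\, b_{2d-2e}(W)$, and $P(\eta) \not= 0$ by Theorem \ref{thm22} (2). If $P(\alpha) \not= 0$, then
$$g^*\eta^e \in \alpha^{2e-d} \cdot \IH^{2d-2e}(Z)\,\, ,$$
whence $\alpha \notin \Omega_e(g, \eta)$. This proves the first assertion. The second one follows, because the equation of a hyperplane on which $P$ vanishes is a factor of $P$.
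\end{proof}

\section{A finiteness criterion for families of rational curves}\label{sect3}

In this section, $X$ is a smooth projective variety and $\eta \in H^2(X)$ is the class of an ample divisor. We prove Theorem \ref{thm33}, on which all the results of Section \ref{sect1} rest.

\begin{definition}\label{def31}
A \emph{proper family of rational curves} on $X$ consists of a projective variety $V$, a smooth projective morphism $p : U \to V$ whose geometric fibers are isomorphic to $\BP^1$, and a morphism $q : U \to X$ which is non-constant on the fibers of $p$. We denote such a family simply by $V$, and we set
$$Y_V := q(U) \subset X\,\, ,\,\, \Sigma_V := (q \times q)(U \times_V U) \subset Y_V \times Y_V\,\, .$$
We write $[V] \in N_1(X)$ for the class of the push-forward of a fiber of $p$. For $\alpha \in H^2(X)$, we write $\alpha \cdot V$ for the degree of $q^*\alpha$ on a fiber of $p$, and we put
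$$V^{\perp} := \{\alpha \in H^2(X)\, |\, \alpha \cdot V = 0\}\,\, .$$
\end{definition}

Since $V$ is connected, $[V]$ and $\alpha \cdot V$ do not depend on the fiber. As $\eta \cdot V > 0$, the subspace $V^{\perp}$ is a hyperplane. Both $Y_V$ and $\Sigma_V$ are irreducible. Every point of $Y_V$ lies on a curve of the family. Hence the two projections $\Sigma_V \to Y_V$ are surjective, with fibers of positive dimension.

The following lemma is our substitute for the contraction of the curves of $V$.

\begin{lemma}\label{lem32}
Let $V$ be a proper family of rational curves on $X$. Put $e := \dim Y_V$ and $s := \dim \Sigma_V$, and let $h : Y' \to Y_V$ be an alteration. Then
$$(h^*\alpha)^{2e-s+1} = 0$$
in $H^*(Y')$ for all $\alpha \in V^{\perp}$.
\end{lemma}

\begin{proof}
Put $f := s-e$, so that $1 \le f \le e$. We have $p_*\Lambda = \Lambda$, $R^1p_*\Lambda = 0$ and $R^2p_*\Lambda \simeq \Lambda$. So the Leray spectral sequence gives an exact sequence
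$$H^2(V) \to H^2(U) \to \Lambda\,\, ,$$
in which the second map is the degree on a fiber. Hence $q^*\alpha$ comes from $V$. In particular, the two pull-backs of $\alpha$ to $U \times_V U$ coincide.

The fiber product of $U \times_V U$ and $Y' \times Y'$ over $Y_V \times Y_V$ is projective and maps onto $\Sigma_V$. Choose a closed subvariety of it which maps generically finitely onto $\Sigma_V$, and let $S$ be an alteration of this subvariety. Then $\dim S = e+f$. We have two morphisms $a, b : S \to Y'$ such that $(h \circ a, h \circ b) : S \to \Sigma_V$ is an alteration which factors through $U \times_V U$. Writing $\alpha' := h^*\alpha$ and $\eta' := h^*\eta$, we obtain
\begin{equation}\label{eq31}
a^*\alpha' = b^*\alpha'\,\, .
\end{equation}

Since $H^{2e}(Y')$ is one dimensional, there is a constant $c \in \Lambda$ such that
$$\int_S a^*\xi \cdot b^*\eta'^f = c \int_{Y'} \xi$$
for all $\xi \in H^{2e}(Y')$. We claim that $c \not= 0$. For $\xi = \eta'^e$, the left hand side is a positive multiple of the intersection number $(\eta_1^e \cdot \eta_2^f \cdot \Sigma_V)$, where $\eta_i$ is the pull-back of $\eta$ by the $i$-th projection. This number is positive. Indeed, the first projection maps $\Sigma_V$ onto the $e$-dimensional variety $Y_V$, and $\eta_2$ is ample on its general fibers, which have dimension $f$. This proves the claim.

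Now let $\beta \in H^{2f-2}(Y')$ be any class. By (\ref{eq31}), we have
\begin{align*}
c \int_{Y'} \alpha'^{e-f+1} \cdot \beta
&= \int_S a^*(\alpha'^{e-f+1} \cdot \beta) \cdot b^*\eta'^f\\
&= \int_S a^*\beta \cdot b^*(\alpha'^{e-f+1} \cdot \eta'^f)\,\, .
\end{align*}
The last integral vanishes, because $\alpha'^{e-f+1} \cdot \eta'^f \in H^{2e+2}(Y') = 0$. Thus $\alpha'^{e-f+1} = 0$ by Poincar\'e duality on $Y'$. As $e-f = 2e-s$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm33}
Let $Z \subset X$ be a closed subvariety of dimension $d$, and let $g : W \to Z \subset X$ be an alteration of $Z$. Consider the proper families $V$ of rational curves on $X$ such that
$$Y_V \subset Z\,\, ,\,\, \dim \Sigma_V > d\,\, .$$
\begin{enumerate}
\item For such a family, $e := \dim Y_V$ satisfies $d < 2e \le 2d$, and
$$V^{\perp} \subset \Omega_e(g, \eta)\,\, .$$
\item The classes $[V]$ of all such families lie on at most $\lambda(W)$ rays of $N_1(X)$.
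\end{enumerate}
\end{theorem}

\begin{proof}
Let $s := \dim \Sigma_V$. Then $d < s \le 2e \le 2d$, and
\begin{equation}\label{eq32}
2e-d \ge 2e-s+1\,\, .
\end{equation}
Choose a closed subvariety of $g^{-1}(Y_V)$ which maps generically finitely onto $Y_V$, and take an alteration $Y'$ of it. We obtain a morphism $j : Y' \to W$ such that $h := g \circ j$ is an alteration of $Y_V$.

Suppose that some $\alpha \in V^{\perp}$ is not in $\Omega_e(g, \eta)$. Then
$$g^*\eta^e = (g^*\alpha)^{2e-d} \cdot \beta$$
for some $\beta \in H^{2d-2e}(W)$. Pulling back by $j$, and using (\ref{eq32}) and Lemma \ref{lem32}, we get
$$h^*\eta^e = (h^*\alpha)^{2e-d} \cdot j^*\beta = 0\,\, .$$
This is impossible, as $\int_{Y'} h^*\eta^e = \deg h \cdot (\eta^e \cdot Y_V) > 0$. Hence (1) holds.

By (1) and Proposition \ref{prop23}, the number of the hyperplanes $V^{\perp}$ is at most
$$\sum_{d < 2e \le 2d} (2e-d)\, b_{2d-2e}(W) = \lambda(W)\,\, .$$
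If $V_1^{\perp} = V_2^{\perp}$, then $\alpha \cdot V_1 = t\, (\alpha \cdot V_2)$ for all $\alpha \in H^2(X)$, where $t$ is the positive rational number $(\eta \cdot V_1)/(\eta \cdot V_2)$. Applying this to divisor classes, we find that $[V_1] = t\, [V_2]$. This proves (2).
\end{proof}

\section{Effective case}\label{sect4}

In this section, $k$ is still of arbitrary characteristic. We prove Theorem \ref{thm13} and deduce Theorem \ref{thm12} (1).

Let $X$ be a smooth projective variety of dimension $n$, and fix a very ample divisor $H$ on $X$. For an extremal ray $R$, let $C_R$ be a rational curve of the smallest $H$-degree among the rational curves with class in $R$. Since the classes in $R$ are proportional, the cone theorem gives
\begin{equation}\label{eq41}
1 \le -K_X \cdot C_R \le n+1\,\, .
\end{equation}

The next lemma is a form of the inequality of Ionescu \cite{Io86} and Wi\'sniewski \cite{Wi91}. We include the standard argument.

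\begin{lemma}\label{lem41}
For each extremal ray $R$, there is a proper family $V$ of rational curves on $X$ such that
$$[V] = [C_R]\,\, ,\,\, Y_V \subset E(R)\,\, ,\,\, \dim \Sigma_V \ge n\,\, .$$
\end{lemma}

\begin{proof}
By the extremality of $R$ and the choice of $C_R$, we have:

\smallskip
\noindent
$(*)$ $[C_R]$ is not the class of a sum of two or more rational curves, counted with multiplicities.
\smallskip

Let $\sM$ be the moduli stack of unpointed stable maps of genus zero to $X$ with numerical class $[C_R]$. It is proper, with a projective coarse moduli scheme (see \cite[Section 2]{AO01} for arbitrary characteristic). By $(*)$, such a stable map has exactly one non-contracted component, which maps birationally onto its image. By stability, there is then no contracted component. So every point of $\sM$ is a morphism $\BP^1 \to X$ which is birational onto its image. Such a morphism is an embedding on a dense open subset, and therefore its automorphism group scheme is trivial. Thus $\sM$ is a projective scheme, and its universal curve is smooth with fibers $\BP^1$.

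Let $u_0 : \BP^1 \to X$ be the normalization of $C_R$, parametrized so that $u_0(0) \not= u_0(\infty)$. By \cite[Theorem II.1.2]{Ko96}, there is an irreducible component $M$ of ${\rm Hom}\,(\BP^1, X)$ through $u_0$ such that
\begin{equation}\label{eq42}
\dim M \ge \chi(\BP^1, u_0^*T_X) = n - K_X \cdot C_R \ge n+1\,\, .
\end{equation}
Let $V$ be an irreducible component of $\sM$, with its reduced structure, which contains the image of $M$. The universal curve makes $V$ a proper family of rational curves with $[V] = [C_R]$. In particular $Y_V \subset E(R)$.

Consider the morphism
$${\rm ev} : M \to X \times X\,\, ;\,\, u \mapsto (u(0), u(\infty))\,\, .$$
Its image is contained in $\Sigma_V$, and a general $u \in M$ satisfies $u(0) \not= u(\infty)$. Suppose that the fiber of ${\rm ev}$ had dimension at least $2$ at such a point $u$. Then, by Mori's bend and break (\cite[Proposition 3.2]{De01}), the cycle $u_*\BP^1$ would be numerically equivalent to a non-integral effective cycle with rational components. This contradicts $(*)$. Hence $\dim \Sigma_V \ge \dim M - 1 \ge n$.
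\end{proof}

\begin{proof}[Proof of Theorem \ref{thm13}]
Let $R$ be an extremal ray with $E(R) \subset Z_1 \cup \cdots \cup Z_m$, and let $V$ be the family given by Lemma \ref{lem41}. Since $Y_V$ is irreducible, it lies in some $Z_i$. Moreover
$$\dim \Sigma_V \ge n > \dim Z_i\,\, .$$
As $[V]$ spans $R$, Theorem \ref{thm33} (2) leaves at most $\lambda(W_i)$ possibilities for $R$ for each $i$. This gives the bound. The last assertion follows by applying it to the irreducible components of the closure of the union of the loci.
\end{proof}

\begin{corollary}\label{cor42}
An effective divisor $D$ on a smooth projective variety $X$ is negative on only finitely many extremal rays. In particular, Theorem \ref{thm12} (1) holds.
\end{corollary}

\begin{proof}
If $D \cdot R < 0$, then every curve with class in $R$ lies in ${\rm Supp}\, D$, and hence so does $E(R)$. Thus Theorem \ref{thm13} applies. If $\kappa(X) \ge 0$, we take $D \in |mK_X|$ for a suitable $m > 0$. This divisor is negative on all extremal rays.
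\end{proof}

\begin{remark}\label{rem43}
\begin{enumerate}
\item We have $\lambda(W) = 1$ for a curve and $\lambda(W) = 2$ for a surface. So Theorem \ref{thm13} recovers the known fact that a prime divisor on a smooth threefold contains the loci of at most two extremal rays. From $\dim W = 3$ on, higher Betti numbers enter the bound.
\item The decisive use of the smoothness of $X$ and of the $K_X$-negativity of $R$ is the estimate (\ref{eq42}). Neither assumption can be dropped. Lesieutre's threefold \cite{Le18} is singular, and the rays in Uehara's examples \cite{Ue04} are $K_X$-trivial.
\end{enumerate}
\end{remark}

\section{Pseudo-effective case}\label{sect5}

From now on $k = \C$. We prove Theorems \ref{thm14} and \ref{thm15}. What we need is a single divisor containing all the loci in question, and it is provided by Proposition \ref{prop52}. Set
$$m_n := \frac{n^2+n+2}{2}\,\, ,\,\, c_n := n(n+1)\, m_n\,\, .$$
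For an effective $\Q$-divisor $\Delta$, we denote its multiplier ideal by $\sJ(\Delta)$. Let us recall two results on global generation.

\begin{theorem}\label{thm51}
Let $X$ be a smooth complex projective variety of dimension $n$.
\begin{enumerate}
\item If $L$ is an ample divisor, then $\sO_X(K_X + m_nL)$ is globally generated.
\item Let $B$ be a globally generated ample divisor, $\Delta$ an effective $\Q$-divisor, and $F$ an integral divisor such that $F - \Delta$ is ample. Then $\sO_X(K_X + F + nB) \otimes \sJ(\Delta)$ is globally generated.
\end{enumerate}
\end{theorem}

Here (1) is the theorem of Angehrn and Siu \cite{AS95}. The assertion (2) is the usual combination of the Nadel vanishing theorem with Mumford's theorem on regularity (\cite[Theorems 9.4.8 and 1.8.5, Proposition 9.4.26]{La04}). The way we use it in the last step of the next proof goes back to Hacon \cite{Ha04}.

\begin{proposition}\label{prop52}
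Let $X$ be a smooth complex projective variety of dimension $n$. Let $H$ be a very ample divisor and let $D$ be a pseudo-effective Cartier divisor on $X$. Then the divisor
$$G := K_X + c_nD + (n+1)H$$
has a non-zero section which vanishes on $E(R)$ for all extremal rays $R$ with $D \cdot R < 0$.
\end{proposition}

\begin{proof}
For a rational number $0 < \epsilon < 1$, the $\Q$-divisor $c_nD + \epsilon H$ is big. Choose an effective $\Q$-divisor
$$\Delta_{\epsilon} \sim_{\Q} c_nD + \epsilon H\,\, .$$
Let $R$ be an extremal ray with $D \cdot R < 0$. We claim that $\sJ(\Delta_{\epsilon})$ vanishes on $E(R)$ for all sufficiently small $\epsilon$.

Let $\varphi_R : X \to X_R$ be the contraction of $R$ (\cite[Theorem 3.7]{KM98}). Since $-K_X$ is $\varphi_R$-ample, there is an ample Cartier divisor $A$ on $X_R$ such that $L := -K_X + \varphi_R^*A$ is ample. The divisor
$$B := K_X + m_nL = (m_n-1)L + \varphi_R^*A$$
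is ample, and it is globally generated by Theorem \ref{thm51} (1). Take $\epsilon$ so small that $L - \epsilon H$ is ample. Applying Theorem \ref{thm51} (2) to $F = c_nD + L$, we see that $\sO_X(G') \otimes \sJ(\Delta_{\epsilon})$ is globally generated, where
$$G' := K_X + c_nD + L + nB = c_nD + \varphi_R^*A + nB\,\, .$$
As $D$ is Cartier, we have $D \cdot C_R \le -1$. Together with (\ref{eq41}), this gives
$$G' \cdot C_R \le -c_n + n(m_n-1)(n+1) < 0\,\, .$$
So all sections of $\sO_X(G')$ vanish on every curve with class in $R$, hence on $E(R)$. Since $\sO_X(G') \otimes \sJ(\Delta_{\epsilon})$ is generated by such sections, the claim follows.

Now take finitely many extremal rays on which $D$ is negative, and an $\epsilon$ for which the claim holds for all of them. By Theorem \ref{thm51} (2), applied to $B = H$ and $F = c_nD + H$, the non-zero sheaf $\sO_X(G) \otimes \sJ(\Delta_{\epsilon})$ is globally generated. Hence $G$ has a non-zero section vanishing on the loci of these rays.

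Thus the subspaces
$$\{\sigma \in H^0(X, \sO_X(G))\, |\, \sigma|_{E(R)} = 0\}\,\, ,\,\, D \cdot R < 0\,\, ,$$
have the property that any finitely many of them have a non-zero intersection. As $H^0(X, \sO_X(G))$ is finite dimensional, the intersection of all of them is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm14} and Theorem \ref{thm12} (2)]
Apply Theorem \ref{thm13} to the components of the zero divisor of the section in Proposition \ref{prop52}. This proves Theorem \ref{thm14}. We have seen in Section \ref{sect1} that Theorem \ref{thm12} (2) is a special case.
\end{proof}

\begin{remark}\label{rem53}
The proof of Theorem \ref{thm12} (2) uses neither the existence of a minimal model of $X$ nor the existence of a pluricanonical form on $X$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm15}]
After a general linear projection or a linear embedding, we may assume that $X \subset \BP^{2n+1}$. Let $H$ be a hyperplane section and let $\eta$ be its class. A general curve section of $X$ has genus at most $(\delta-1)(\delta-2)/2$. Hence $K_X \cdot H^{n-1} \le \delta^2$ by the adjunction formula. By Proposition \ref{prop52} for $D = K_X$, the loci of all extremal rays lie in one effective divisor of degree at most
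$$\delta' := (c_n+1)\delta^2 + (n+1)\delta\,\, .$$
This divisor has at most $\delta'$ irreducible components.

Consider the pairs $(X, Z)$, where $X \subset \BP^{2n+1}$ is a smooth variety of dimension $n$ and degree $\delta$, and $Z \subset X$ is a prime divisor of degree at most $\delta'$. These pairs form a bounded family. We resolve the singularities of $Z$ over the generic points of the parameter space, after a finite extension if necessary, and use generic smoothness and Noetherian induction. We obtain finitely many smooth connected varieties $T$, each equipped with smooth projective families ${\mathcal X} \subset \BP^{2n+1} \times T$ and ${\mathcal W}$ over $T$ and with a $T$-morphism ${\mathcal W} \to {\mathcal X}$, such that every pair $(X, Z)$ has a resolution $g : W \to Z \subset X$ which occurs as a fiber of one of these morphisms.

Over each $T$, the cohomology rings of the fibers form local systems, in which $g^*$, $\eta$ and $c_1(K_X)$ are locally constant. Therefore the data
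\begin{equation}\label{eq51}
\big(g^* : H^*(X) \to H^*(W)\, ,\, \eta\, ,\, c_1(K_X)\big)
\end{equation}
fall into finitely many isomorphism classes. In particular, $\lambda(W)$ is bounded in terms of $n$ and $\delta$. By Theorem \ref{thm13}, so is the number of extremal rays.

It remains to bound the degrees. Let $R$ be an extremal ray, and let $V$ be as in Lemma \ref{lem41}. Then $Y_V \subset Z$ for one of the pairs $(X, Z)$ above. By Theorem \ref{thm33} (1), the hyperplane $V^{\perp}$ lies in some $\Omega_e(g, \eta)$. These sets are defined in terms of (\ref{eq51}) alone, and they contain only finitely many hyperplanes by Proposition \ref{prop23}. The hyperplane $V^{\perp}$ determines the linear form $\alpha \mapsto \alpha \cdot V$ up to a scalar. So, together with (\ref{eq51}), it determines the ratio
$$\frac{\eta \cdot V}{-c_1(K_X) \cdot V} = \frac{H \cdot C_R}{-K_X \cdot C_R}\,\, .$$
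Hence this ratio belongs to a finite set depending only on $n$ and $\delta$. By (\ref{eq41}), the degree $H \cdot C_R$ is bounded as well.
\end{proof}

We close with an application to dynamics. Aprodu, Kebekus and Peternell \cite[Remark 3.3]{AKP07} observed that an iterate of an \'etale endomorphism preserves every extremal ray, provided that there are only finitely many. This proviso can now be removed for non-uniruled manifolds.

\begin{corollary}\label{cor54}
Let $X$ be a non-uniruled smooth complex projective variety. Then there is an integer $m \ge 1$ with the following property. For every surjective endomorphism $f$ of $X$ and every extremal ray $R$, with contraction $\varphi_R : X \to X_R$, there is a surjective endomorphism $f_R$ of $X_R$ such that
$$\varphi_R \circ f^m = f_R \circ \varphi_R\,\, .$$
\end{corollary}

\begin{proof}
Since $X$ is not uniruled, $f$ is \'etale (\cite[Corollary 4.2]{AKP07}). So $f_*$ permutes the extremal rays (\cite[Proposition 4.2]{Fu02}, \cite[Proposition 3.2]{AKP07}). Their number $\nu$ is finite by Theorem \ref{thm12} (2). Put $m := \nu!$. Then $f^m_*R = R$ for all $R$, and hence $\varphi_R \circ f^m$ contracts every curve contracted by $\varphi_R$. As $\varphi_{R*}\sO_X = \sO_{X_R}$, the morphism $\varphi_R \circ f^m$ factors through $\varphi_R$ by the rigidity lemma (\cite[Lemma 1.15]{De01}).
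\end{proof}

\begin{thebibliography}{BDPP13}

\bibitem[AO01]{AO01} D. Abramovich, F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, in: Advances in algebraic geometry motivated by physics, Contemp. Math. {\bf 276}, Amer. Math. Soc. (2001), 89--100.

\bibitem[AS95]{AS95} U. Angehrn, Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. {\bf 122} (1995), 291--308.

\bibitem[AKP07]{AKP07} M. Aprodu, S. Kebekus, T. Peternell, \emph{Endomorphisms of projective varieties}, arXiv:0705.4602.

\bibitem[BBD82]{BBD82} A. A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque {\bf 100} (1982).

\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. {\bf 22} (2013), 201--248.

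\bibitem[De01]{De01} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Universitext, Springer (2001).

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 83} (1996), 51--93.

\bibitem[Fu02]{Fu02} Y. Fujimoto, \emph{Endomorphisms of smooth projective 3-folds with non-negative Kodaira dimension}, Publ. Res. Inst. Math. Sci. {\bf 38} (2002), 33--92.

\bibitem[Ha04]{Ha04} C. D. Hacon, \emph{A derived category approach to generic vanishing}, J. Reine Angew. Math. {\bf 575} (2004), 173--187.

\bibitem[Io86]{Io86} P. Ionescu, \emph{Generalized adjunction and applications}, Math. Proc. Cambridge Philos. Soc. {\bf 99} (1986), 457--472.

\bibitem[KMM87]{KMM87} Y. Kawamata, K. Matsuda, K. Matsuki, \emph{Introduction to the minimal model problem}, in: Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. {\bf 10} (1987), 283--360.

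\bibitem[Ko96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) {\bf 32}, Springer (1996).

\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. {\bf 134}, Cambridge Univ. Press (1998).

\bibitem[La04]{La04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Ergeb. Math. Grenzgeb. (3) {\bf 48}, {\bf 49}, Springer (2004).

\bibitem[Le18]{Le18} J. Lesieutre, \emph{Some constraints on positive entropy automorphisms of smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 51} (2018), 1507--1547; arXiv:1503.07834.

\bibitem[MZ18]{MZ18} S. Meng, D.-Q. Zhang, \emph{Building blocks of polarized endomorphisms of normal projective varieties}, Adv. Math. {\bf 325} (2018), 243--273.

\bibitem[Mo82]{Mo82} S. Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. (2) {\bf 116} (1982), 133--176.

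\bibitem[Ue04]{Ue04} H. Uehara, \emph{Calabi--Yau threefolds with infinitely many divisorial contractions}, J. Math. Kyoto Univ. {\bf 44} (2004), 99--118.

\bibitem[Wi91]{Wi91} J. A. Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. {\bf 417} (1991), 141--157.

\bibitem[Wi98]{Wi98} J. A. Wi\'sniewski, \emph{Cohomological invariants of complex manifolds coming from extremal rays}, Asian J. Math. {\bf 2} (1998), 289--301; arXiv:math/9803010.

\end{thebibliography}

\end{document}
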